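\documentclass[10pt]{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ddiv}{\mathrm{div}\,}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Time-periodic weak solutions and attractors for the compressible Navier--Stokes system with anisotropic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional isentropic Navier--Stokes system whose viscous stress is given by an arbitrary bounded, measurable and coercive tensor. For every adiabatic exponent $\gamma>3/2$ and every bounded time-periodic force we construct a time-periodic weak solution of prescribed mass. We also show that weak solutions approach a compact attractor. Neither the force nor the anisotropy has to be small. The main step is to prove that oscillations of the density decay at a universal rate, although the classical effective viscous flux identity is lost.
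\end{abstract}

\section{Introduction}

This paper concerns a viscous gas which fills a container and is stirred by an external force, in the case when the viscosity depends on direction and position. The density $\vr$ and the velocity $u$ obey
\begin{equation}\label{main}
\begin{aligned}
\vr_t+\ddiv(\vr u)&=0,\\
(\vr u)_t+\ddiv(\vr u\otimes u)-\ddiv(\A\nabla u)+\nabla\vr^\gamma&=\vr f,\qquad u|_{\partial\Omega}=0,
\end{aligned}
\end{equation}
where $\Omega\subset\R^3$ is a smooth bounded domain. About the fourth-order tensor $\A=\A(x)$ we assume only that, for some $\nu>0$,
\begin{equation}\label{coercive}
\A\in L^\infty(\Omega),\qquad \int_\Omega\A\nabla v:\nabla v\ \geq\ \nu\int_\Omega|\nabla v|^2\quad\text{for all }v\in H^1_0(\Omega).
\end{equation}
A basic example is the eddy viscosity of geophysical flows, $\mu_1(\partial_1^2+\partial_2^2)u+\mu_2\partial_3^2u+\lambda\nabla\ddiv u$, in which $\mu_1$ and $\mu_2$ may differ by orders of magnitude. We ask whether a periodic force produces a periodic motion, and what happens to weak solutions as $t\to\infty$.

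For isotropic viscosity both questions have been studied within the theory of Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, which covers $\gamma>3/2$ (see \cite{HPZ} for a recent extension of the existence theory on the torus). Time-periodic weak solutions were constructed in \cite{FMPS} for $\gamma\geq9/5$ and in \cite{CaiTan} for $\gamma>5/3$. Heat-conducting fluids and inflow problems are treated in \cite{FMNP,AxPo,AbFe}. Feireisl and Petzeltov\'a proved the existence of an absorbing set for $\gamma>5/3$ \cite{FPabs} and the asymptotic compactness of bounded trajectories \cite{FPcomp}. All these results obtain the compactness of the density from the effective viscous flux identity, a pointwise relation between weak limits which relies on isotropy.

Much less is known for anisotropic viscosity. Bresch and Jabin \cite{BJ} solved the initial-value problem for large $\gamma$ and small anisotropy. Bresch and Burtea treated general tensors when inertia is neglected \cite{BB1}, and the steady problem for large $\gamma$ under restrictions on the anisotropy \cite{BB2}. We know of no result on periodic weak solutions or attractors. The evolutionary arguments of \cite{BJ,BB1} propagate compactness from the initial data. In our two problems there is no time at which the density is known to be compact, so we have to show that oscillations are actually damped.

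\subsection{Main result and structure of the paper}

We write $p=\vr^\gamma$ and extend $\vr,u$ by zero outside $\Omega$. Let $\RR$ be the class of $b\in C^1[0,\infty)\cap C^2(0,\infty)$ such that $b'$ has compact support and $sb''(s)$ is bounded. A \emph{weak solution of mass $M$} on an open interval $I$ is a pair $\vr\geq0$, $u\in L^2_{loc}(I;H^1_0)$ with
\[
\int\vr=M,\qquad E:=\int\Big(\frac12\vr|u|^2+\frac{\vr^\gamma}{\gamma-1}\Big)\in L^\infty_{loc}(I),
\]
which has the following properties. The momentum equation holds in $\mathcal D'(I\times\Omega)$. The continuity equation and its renormalized form
\begin{equation}\label{ren}
b(\vr)_t+\ddiv(b(\vr)u)+(\vr b'(\vr)-b(\vr))\ddiv u=0,\qquad b\in\RR,
\end{equation}
hold in $\mathcal D'(I\times\R^3)$. Finally,
\begin{equation}\label{energy}
E'+\int\A\nabla u:\nabla u\leq\int\vr f\cdot u\quad\text{in }\mathcal D'(I).
\end{equation}
By \eqref{energy}, $E$ has a right-continuous representative, which we always use. Moreover $\vr\in C(I;L^1)$ and $\vr u\in C_{weak}(I;L^{2\gamma/(\gamma+1)})$, see \cite{Fbook}.

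\begin{thm}\label{periodic}
Let $\gamma>3/2$ and assume \eqref{coercive}. For all $M,T>0$ and every $T$-periodic $f\in L^\infty(\R\times\Omega)$, system \eqref{main} has a $T$-periodic weak solution of mass $M$.
\end{thm}

\begin{thm}\label{longtime}
Let $\gamma>3/2$, assume \eqref{coercive} and fix $M,F>0$. There is $L=L(\Omega,\A,\gamma,M,F)$ such that the following holds for weak solutions of mass $M$ on $(0,\infty)$ with $\|f\|_{L^\infty}\leq F$ and $E\leq E_0$ on $(0,2)$.
\begin{enumerate}
\item[(i)] $E(t)\leq L$ for $t>E_0+1$.
\item[(ii)] Let $(\vr_n,u_n)$ be such solutions with forces $f_n$, and let $t_n\to\infty$. Along a subsequence $f_n(t_n+\cdot)\rightharpoonup^*f$ and
\[
\vr_n(t_n+\cdot)\to\vr\ \text{ in }C(J;L^1),\qquad (\vr_nu_n)(t_n+\cdot)\to\vr u\ \text{ in }C_{weak}(J;L^{\frac{2\gamma}{\gamma+1}})
\]
for every compact interval $J$, where $(\vr,u)$ is a weak solution on $\R$ with force $f$ and $E\leq L$.
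\end{enumerate}
\end{thm}

Theorem \ref{longtime} yields an attractor. Given $f$, let $\mathcal F$ be the set of weak-$*$ limits of $f(t_n+\cdot)$ with $t_n\to\infty$. Consider the states $(\vr,\vr u)(0)$ of all weak solutions on $\R$ with mass $M$, $E\leq L$ and force in $\mathcal F$. By (ii) they form a compact subset of $L^1\times L^{2\gamma/(\gamma+1)}_{weak}$. This set attracts the weak solutions driven by $f$, uniformly for bounded $E_0$.

Both theorems rest on Proposition \ref{damping}: along any sequence of solutions on $(0,\infty)$ with bounded energy, however oscillatory at $t=0$, the weak limits satisfy
\[
\int\big(\overline{\vr^\gamma}-\vr^\gamma\big)^{1/\gamma}(t)\leq Ct^{-1/\gamma}.
\]
The defect $\overline{\vr^\gamma}-\vr^\gamma$ was used for non-Newtonian stresses by Feireisl, Liao and M\'alek \cite{FLM} and by Pokorn\'y and Szlenk \cite{PS}. As in \cite{PS}, we estimate the effective flux as a singular integral of the viscous stress. Raising the defect to the power $1/\gamma$ is a device of Bresch and Burtea \cite{BB1}. What we add is a pointwise coercive lower bound for the correlation of the pressure and $\ddiv u$, valid in the presence of inertia. Since the argument needs a pure power law, we cannot approximate with an artificial pressure, and we mollify the inertia instead.

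Section \ref{apriori} contains the uniform energy bound. Approximate periodic solutions are constructed in Section \ref{approx}. In Section \ref{compact} we prove the decay of oscillations and both theorems.

\subsection{Preliminaries}

A single integral without a domain is taken over $\Omega$, and $\iint$ over $\Omega$ and the time interval at hand. We write $\|\cdot\|_q$ for the norm in $L^q(\Omega)$, $\|\cdot\|_{L^q}$ for the space-time norm, $\{g\}$ for the mean over $\Omega$, and $d(x)=\mathrm{dist}(x,\partial\Omega)$. Convolutions act in $x$. We fix an even mollifier $\omega_h$ supported in $\{|z|<h\}$ and let $\omega_0*g=g$.

\paragraph{The Bogovskii operator.} There is a linear operator $\BB$ on functions of zero mean with $\ddiv\BB g=g$. For $1<q<\infty$ it is bounded from $L^q$ to $W^{1,q}_0$, and from $(W^{1,q'}(\Omega))^*$ to $L^q$, see \cite{GHH} and \cite[Theorem 10.11]{FN}.

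\paragraph{Renormalization.} Let $u\in L^2_{loc}(I;H^1_0)$. We use two known facts.

(R1) Let $z\in L^2_{loc}$, $g\in L^1_{loc}$ and $z_t+\ddiv(zu)\leq g$. For every nondecreasing $\beta\in C^1$ with bounded derivative,
\[
\beta(z)_t+\ddiv(\beta(z)u)+(z\beta'(z)-\beta(z))\ddiv u\leq\beta'(z)g.
\]
Equalities are preserved, and for them $\beta$ need not be monotone. This follows from the commutator lemma of \cite{DL}.

(R2) Let $(\vr_n,u_n)$ satisfy \eqref{ren}, with $\vr_n\rightharpoonup\vr$ in $L^1$ and $u_n\rightharpoonup u$ in $L^2H^1$. If
\[
\sup_k\limsup_n\|\min(\vr_n,k)-\min(\vr,k)\|_{L^q}<\infty\quad\text{for some }q>2,
\]
then $(\vr,u)$ satisfies \eqref{ren}. This is Feireisl's lemma on the oscillation defect measure, see \cite[Lemma 3.8]{FN}.

\paragraph{Singular kernels.} By a \emph{kernel} we mean a smooth $\Gamma:\R^3\setminus\{0\}\to\R^3$ which is homogeneous of degree $-2$. Put $\Gamma_R=\eta(\cdot/R)\Gamma$, where $\eta\in C_c^\infty(\{|z|<1\})$ equals $1$ for $|z|\leq1/2$. By the Calder\'on--Zygmund theorem and scaling, the operators $\nabla\Gamma*$ and $\nabla\Gamma_R*$ are bounded on $L^q$ for $1<q<\infty$, uniformly in $R$. Since $\|\Gamma_R\|_{L^1(\R^3)}=CR$, we have $\nabla\Gamma_R*g\to0$ in $L^q$ as $R\to0$ for every $g\in L^q$. Set
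\[
K_R(z)=|z|^{-2}\log(4R/|z|)\,\mathbf 1_{|z|<2R}.
\]

\begin{lem}\label{kernel}
Let $B$ be bounded and supported in $\overline\Omega$, with $B_t+\ddiv(Bu)=g\in L^2$ and $u\in L^2H^1_0$. For $0\leq h\leq R$ the field $\psi=\omega_h*\Gamma_R*B$ satisfies
\[
|\psi_t+u\cdot\nabla\psi|\leq C\,K_R*\big(|g|+\|B\|_{L^\infty}|\nabla u|\big),\qquad C=C(\Gamma).
\]
\end{lem}

\begin{proof}
For $h>0$ the function $G=\omega_h*\Gamma_R$ is smooth, vanishes for $|z|\geq2R$, and obeys $|G|+|z||\nabla G|\leq C|z|^{-2}$. We have
\[
(\psi_t+u\cdot\nabla\psi)(x)=G*g(x)+\int_{\R^3}\nabla G(z)\big(u(x)-u(x-z)\big)B(x-z)\,dz.
\]
Integration along rays gives
\[
\int_{|z|<2R}\frac{|u(x)-u(x-z)|}{|z|^3}\,dz\leq\int_{|z|<2R}\frac{\log(2R/|z|)}{|z|^2}|\nabla u(x-z)|\,dz,
\]
which proves the bound. The case $h=0$ follows by letting $h\to0$.
\end{proof}

\section{A priori estimates}\label{apriori}

For later use we allow a friction term $-\kappa\vr u$, $0\leq\kappa\leq1$, on the right of the momentum equation. Inequality \eqref{energy} is assumed as before.

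\begin{prop}\label{dich}
There is $L=L(\Omega,\A,\gamma,M,F)$, independent of $\kappa$, such that every weak solution with $\|f\|_{L^\infty}\leq F$ satisfies
\[
\sup_{[t_0,t_0+1]}E\geq L\quad\Longrightarrow\quad E(t_0+1)\leq E(t_0)-1.
\]
\end{prop}

This form of the statement is taken from \cite{FPabs}. To reach $\gamma>3/2$ we bound a Riesz potential of the density, as is done for steady flows (see \cite{FSW,PW}, also for test functions built from $d$). We obtain the bound from an analogue of the interaction Morawetz inequality of \cite{CKSTT}.

\begin{proof}
Let $\EE=\sup_{[t_0,t_0+1]}E\geq1$ and suppose that $E(t_0+1)>E(t_0)-1$. We show that $\EE$ is bounded. All time integrals are taken over $(t_0,t_0+1)$. Since $\int\vr|u|\leq CE^{1/2}$, the energy inequality gives
\begin{equation}\label{start}
\iint|\nabla u|^2\leq C\EE^{1/2},\qquad E\geq\EE-C\EE^{1/2}\quad\text{on }[t_0,t_0+1].
\end{equation}
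Hence, for test fields vanishing on $\partial\Omega$, the momentum equation yields
\begin{equation}\label{test}
\iint\vr u\cdot(\varphi_t+u\cdot\nabla\varphi)+p\,\ddiv\varphi\leq C\EE^{1/2}\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^2}\big).
\end{equation}
The fields used below have bounded divergence and are admissible by approximation.

\textbf{The boundary layer.} Let $\mathbf n$ be a smooth field equal to $\nabla d$ on $\{d<\ell_*\}$, and let $\EE^{-1}\leq\ell\leq\ell_*$. For $\varphi=\min(d/\ell,1)\mathbf n$ we have $\nabla\varphi=\ell^{-1}\mathbf 1_{d<\ell}\,\mathbf n\otimes\mathbf n+O(1)$. The leading part of the convective term is nonnegative and $\|\nabla\varphi\|_{L^2}\leq C\ell^{-1/2}$. Therefore
\begin{equation}\label{P}
\int_{t_0}^{t_0+1}P\,dt\leq C\ell\EE,\qquad P:=\int_{\{d<\ell\}}p.
\end{equation}

\textbf{The interaction estimate.} Take $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$, $\chi=1$ on $\{d\geq\ell\}$ and $|\nabla\chi|\leq C/\ell$. Put
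\[
g(z)=\frac{z}{(|z|^2+\sigma^2)^{1/2}},\qquad\varphi=\chi\;g*(\chi\vr).
\]
The matrix $\nabla g$ is even and positive semidefinite, with $|\nabla g|\leq C/|z|$ and $\ddiv g\geq2(|z|^2+\sigma^2)^{-1/2}$. As $|z|^{-1}\in L^2_{loc}$, we get $\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^2}\leq C/\ell$. We compute $\varphi_t$ from the continuity equation. The terms in \eqref{test} which contain $\nabla\chi$ are $O(\EE/\ell)$. The remaining inertial terms add up to the time integral of
\[
\frac12\int_\Omega\int_\Omega(\chi\vr)(x)(\chi\vr)(y)\,\big(u(x)-u(y)\big)\cdot\nabla g(x-y)\big(u(x)-u(y)\big)\,dx\,dy\geq0.
\]
Letting $\sigma\to0$ we obtain
\begin{equation}\label{Q}
\int_{t_0}^{t_0+1}Q\,dt\leq\frac{C\EE}{\ell},\qquad Q:=\int_{\{d\geq\ell\}}\int_{\{d\geq\ell\}}\frac{p(x)\vr(y)}{|x-y|}\,dx\,dy.
\end{equation}

\textbf{The kinetic energy.} Because $\gamma>3/2$, we can fix $a>1$ such that
\[
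a<\min\Big\{\frac{3\gamma-3}{\gamma},\frac{3\gamma-2}{\gamma+1}\Big\},\qquad\beta:=\max\Big\{\frac{a}{4(\gamma-1)},\frac{5a}{4(3\gamma-2)}\Big\}<\frac12.
\]
Let $m_1(r)$ and $m_2(r)$ be the masses of the parts of a ball $B(x,r)$ lying in $\{d<\ell\}$ and in $\{d\geq\ell\}$. Both are at most $M$, and H\"older's inequality gives
\[
m_1^\gamma\leq Cr^{3\gamma-3}P,\qquad m_2^{\gamma+1}\leq Cr^{3\gamma-2}Q.
\]
We insert these bounds into $(|z|^{-a}*\vr)(x)=a\int_0^\infty(m_1+m_2)r^{-a-1}dr$ and split the two integrals at $r=P^{-1/(3\gamma-3)}$ and $r=Q^{-1/(3\gamma-2)}$. This gives
\[
\Lambda:=\big\||z|^{-a}*\vr\big\|_\infty\leq C\big(P^{\frac a{3\gamma-3}}+Q^{\frac a{3\gamma-2}}\big).
\]
Both exponents are below $1$. For large $\EE$ we may take $\ell=\EE^{-1/4}$ in \eqref{P} and \eqref{Q}, and Jensen's inequality yields $\int\Lambda\,dt\leq C\EE^\beta$.

Fix $R=2\,\mathrm{diam}\,\Omega$. Then $K_R\leq C|z|^{-(3+a)/2}$, and the convolution square of the latter function is $c|z|^{-a}$. Thus
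\[
\|K_R*(\vr|u|)\|^2_{L^2(\R^3)}\leq C\int_\Omega\int_\Omega\frac{(\vr|u|)(x)(\vr|u|)(y)}{|x-y|^a}\,dx\,dy\leq C\Lambda\int\vr|u|^2.
\]
Since $|u|\leq CK_R*|\nabla u|$ in $\Omega$, this estimate and \eqref{start} imply
\begin{equation}\label{kin}
\iint\vr|u|^2\leq C\iint\vr|u|\,K_R*|\nabla u|\leq C\EE^{\frac34+\frac\beta2}.
\end{equation}

\textbf{The internal energy.} Now let $\ell$ be small and $k$ large, both independent of $\EE$. Let $B=b(\vr/k)$, where $b$ is smooth and increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. We use $\varphi=\chi\,\Gamma_R*B$ with $\Gamma=z/(4\pi|z|^3)$. In $\Omega$ we have $\ddiv(\Gamma_R*B)=B$, and $|\Gamma_R*B|\leq Ck^{-1/3}$ because $|\{\vr>k\}|\leq M/k$. By \eqref{test}, Lemma \ref{kernel} and \eqref{kin},
\[
\iint\chi pB\leq C\ell^{-1}k^{-1/3}\EE+C_\ell\,\EE^{\frac34+\frac\beta2}.
\]
Adding \eqref{P}, \eqref{kin} and the contribution of $\{\vr\leq2k\}$, we find
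\[
\int_{t_0}^{t_0+1}E\,dt\leq C\big(\ell+\ell^{-1}k^{-1/3}\big)\EE+C_{\ell,k}\,\EE^{\frac34+\frac\beta2}.
\]
Choose $\ell$, and then $k$, so that the first term is at most $\EE/2$. As $\beta<1/2$, comparison with \eqref{start} bounds $\EE$.
\end{proof}

If $E(t)\geq L$, the proposition gives $E(t-1)\geq E(t)+1$. Iterating backwards in time proves Theorem \ref{longtime}(i). It also shows that every periodic weak solution satisfies
\begin{equation}\label{perbound}
E\leq L,\quad\text{uniformly in }\kappa\in[0,1].
\end{equation}

\section{Existence of approximate solutions}\label{approx}

For $\eps,h,\kappa\in[0,1]$ put $v=\omega_h*u$ and $j=\vr u-\eps\nabla\vr$, and consider
\begin{equation}\label{app}
\begin{aligned}
\vr_t+\ddiv j&=0,\\
\omega_h*\big[(\vr v)_t+\ddiv(v\otimes j)+\kappa\vr v-\vr f\big]-\ddiv(\A\nabla u)+\nabla\vr^\gamma&=0,
\end{aligned}
\end{equation}
with $u=0$ and $j\cdot n=0$ on $\partial\Omega$. The second equation means that
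\begin{equation}\label{weak}
\iint\vr v\cdot\psi_t+v\cdot(j\cdot\nabla)\psi+\vr(f-\kappa v)\cdot\psi=\iint(\A\nabla u-p\,\mathbb I):\nabla\varphi,\qquad\psi=\omega_h*\varphi,
\end{equation}
for $\varphi\in C_c^\infty(I\times\Omega)$. The energy is now $E=\int(\frac12\vr|v|^2+\frac{\vr^\gamma}{\gamma-1})$, and the energy inequality reads
\begin{equation}\label{energy2}
E'+\int\A\nabla u:\nabla u+\kappa\int\vr|v|^2\leq\int\vr f\cdot v.
\end{equation}
A \emph{$(0,h,\kappa)$-solution} is defined like a weak solution, with \eqref{weak} and \eqref{energy2} replacing the momentum equation and \eqref{energy}. Thus $(0,0,0)$-solutions are weak solutions of \eqref{main}.

We treat the inertial terms in all limit passages by the following version of a standard argument \cite{Lions}.

\begin{lem}\label{inertia}
On a bounded time interval let $E_n$ be bounded, $h_n\to h$, $u_n\rightharpoonup u$ in $L^2H^1_0$ and $\vr_n\rightharpoonup^*\vr$ in $L^\infty L^\gamma$. Put $m_n=\omega_{h_n}*(\vr_nv_n)$. Assume that the functions $t\mapsto\int\vr_n\phi$ and $t\mapsto\int m_n\cdot\varphi$ are precompact in $L^2$ for all $\phi$ and $\varphi$ in dense subsets of $H^1(\Omega)$ and $H^1_0(\Omega)$. Then $\iint\vr_n|v_n-v|^2\to0$, and
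\[
\vr_nu_n\rightharpoonup\vr u,\qquad\vr_nv_n\rightharpoonup\vr v,\qquad\vr_nv_n\otimes u_n\rightharpoonup\vr v\otimes u\qquad\text{in }L^1.
\]
\end{lem}

\begin{proof}
The sequences $\vr_n$ and $m_n$ are bounded in $L^\infty L^q$ for some $q>6/5$, and $L^q$ embeds compactly into $(H^1)^*$. Hence $\vr_n$ converges strongly in $L^2(H^1)^*$, and $m_n$ is precompact in $L^2H^{-1}$. The first fact identifies the weak limits of $\vr_nu_n$ and $\vr_nv_n$ in $L^2L^{6/5}$. The second gives
\[
\iint\vr_n|v_n|^2=\iint m_n\cdot u_n\to\iint\vr|v|^2.
\]
Expanding the square, we get $\iint\vr_n|v_n-v|^2\to0$. Since $\sqrt{\vr_n}u_n$ is bounded in $L^2$, we may replace $v_n$ by $v$ in the last product.
\end{proof}

\begin{prop}\label{exist}
Let $\eps,h,\kappa>0$ and let $f$ be as in Theorem \ref{periodic}. Then \eqref{app} has a $T$-periodic solution of mass $M$ with $u\in L^2H^1_0$, $\vr\in L^{5\gamma/3}$ and $E\in L^\infty$, which satisfies \eqref{energy2} and, over one period,
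\begin{equation}\label{fisher}
\eps\|\nabla\sqrt\vr\|_{L^2}^2\leq\|\vr\|_{L^2}\|\nabla u\|_{L^2}.
\end{equation}
For $b\in\RR$ we have, in $\mathcal D'(\R\times\Omega)$,
\begin{equation}\label{reneps}
b(\vr)_t+\ddiv(b(\vr)u)+(\vr b'(\vr)-b(\vr))\ddiv u=\eps\Delta b(\vr)-\mu_b.
\end{equation}
Here $\mu_b$ is a measure whose total variation over a period is at most $C_b\|\vr\|_{L^2}\|\nabla u\|_{L^2}$, and $\mu_b\geq0$ if $b$ is convex.
\end{prop}

\begin{proof}
Let $X_N$ be the span of the first $N$ members of a sequence in $C_c^\infty(\Omega;\R^3)$ which is dense in $H^3_0$. Let $Y$ be the space of continuous $T$-periodic functions with values in $X_N$.

\textbf{The fixed point.} For $w\in Y$ consider $\vr_t+\ddiv(\vr w)=\eps\Delta\vr$ with the Neumann condition. Its period map is compact and strongly positive on $C(\overline\Omega)$, and it preserves mass. By the Krein--Rutman theorem there is exactly one periodic solution $\vr>0$ of mass $M$. Parabolic regularity bounds $\vr_t$ and $\nabla^2\vr$ in every $L^q$, $q<\infty$, in terms of $\|w\|_Y$. By uniqueness, $\vr$ and $\nabla\vr$ depend continuously on $w$ in the uniform norm.

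With $j=\vr w-\eps\nabla\vr$, we look for $u\in Y$ such that, for all $\varphi\in X_N$ and $\psi=\omega_h*\varphi$,
\[
\frac1N\int u_t\cdot\varphi+\int(\vr v_t+j\cdot\nabla v+\kappa\vr v)\cdot\psi+\int\A\nabla u:\nabla\varphi=\int\vr f\cdot\psi+\int\vr^\gamma\ddiv\varphi.
\]
This is a linear system of ordinary differential equations. The quantity $\int(\frac1N|u|^2+\vr|v|^2)$ strictly decreases along nonzero solutions of the homogeneous system, so there is a unique periodic solution $u=\Phi(w)$. The map $\Phi:Y\to Y$ is continuous and compact.

If $u=s\Phi(u)$ with $s\in[0,1]$, then $E_s=\int(\frac1{2N}|u|^2+\frac12\vr|v|^2+\frac s{\gamma-1}\vr^\gamma)$ satisfies
\[
E_s'+\int\A\nabla u:\nabla u+\kappa\int\vr|v|^2+\frac{4s\eps}\gamma\int|\nabla\vr^{\gamma/2}|^2=s\int\vr f\cdot v.
\]
Since the mass is fixed, $\int\vr^\gamma\leq C(1+\|\nabla\vr^{\gamma/2}\|_2^2)$. Thus $E_s'+cE_s\leq C$ with constants independent of $s$ and $N$, and periodicity bounds $E_s$. Schaefer's theorem provides a fixed point $(\vr_N,u_N)$.

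\textbf{The limit $N\to\infty$.} The energy identity bounds $u_N$ and $\vr_N^{\gamma/2}$ in $L^2H^1$. By interpolation $\vr_N$ is bounded in $L^{5\gamma/3}$, where $5\gamma/3>\gamma+1>2$. Testing the continuity equation by $\log\vr_N$ over a period gives
\[
4\eps\iint|\nabla\sqrt{\vr_N}|^2=-\iint\vr_N\ddiv u_N.
\]
So $\nabla\vr_N$ and $j_N$ are bounded in $L^2L^{6/5}$. By the Aubin--Lions lemma, $\vr_N\to\vr$ in $L^{\gamma+1}$ along a subsequence. This proves \eqref{fisher}. It also proves \eqref{reneps}, with $\mu_b$ a weak limit of $\eps b''(\vr_N)|\nabla\vr_N|^2$.

For $\varphi\in\bigcup X_K$, the function $\int(m_N+\frac1Nu_N)\cdot\varphi$ is bounded in $W^{1,1}(0,T)$, while $u_N/N\to0$ in $L^2$. Hence Lemma \ref{inertia} applies. It also gives
\[
|v_N-v||\nabla\vr_N|=2\sqrt{\vr_N}\,|v_N-v|\,|\nabla\sqrt{\vr_N}|\to0\quad\text{in }L^1.
\]
We can therefore pass to the limit in the equations. Inequality \eqref{energy2} follows by weak lower semicontinuity of the nonnegative form \eqref{coercive}.
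\end{proof}

\begin{lem}\label{bounds}
Let $\theta=\min\{\frac23\gamma-1,\frac14\}$.
\begin{enumerate}
\item[(i)] If a $(0,h,\kappa)$-solution satisfies $E\leq\EE$ on a bounded interval, with $\EE\geq1$, then
\[
\iint\vr^{\gamma+\theta}\leq C\EE^{2/3}\big(1+\|\nabla u\|_{L^2}^2\big),
\]
where $C$ does not depend on $h$ and $\kappa$.
\item[(ii)] For fixed $\kappa>0$, the energy of $T$-periodic $(0,h,\kappa)$-solutions is bounded uniformly in $h$.
\item[(iii)] For fixed $h,\kappa>0$, the solutions from Proposition \ref{exist} have $\|E\|_{L^\infty}$ and $\|\vr\|_{L^{\gamma+1}}$ bounded uniformly in $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This is the usual pressure estimate \cite{FNP}. Take $b\in\RR$ with $0\leq sb'(s)\leq b(s)\leq(1+s)^\theta$ and test \eqref{weak} by $\varphi=\BB(b(\vr)-\{b(\vr)\})$. As $\theta\leq1/4$, we have $\|\varphi\|_\infty+\|\nabla\varphi\|_2+\{b(\vr)\}\leq C$. Using \eqref{ren} we also get
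\[
\|\nabla\psi\|_{\gamma/\theta}\leq C\EE^{\theta/\gamma},\qquad\|\psi_t\|_q\leq C\EE^{\theta/\gamma}\|\nabla u\|_2,\qquad\frac1q=\frac\theta\gamma+\frac16.
\]
Since $(1+\theta)/\gamma\leq2/3$ and $\|u\|_6+\|v\|_6\leq C\|\nabla u\|_2$, the inertial terms are bounded by $C\EE^{2/3}\|\nabla u\|_{L^2}^2$. The terms coming from the endpoints, the force and the friction are $O(\EE^{1/2})$. Hence
\[
\iint p\,b(\vr)\leq C\iint p+C\EE^{2/3}\big(1+\|\nabla u\|_{L^2}^2\big).
\]
Young's inequality absorbs the first term on the right as we let $b(s)\uparrow(1+s)^\theta$.

(ii) Put $\EE=1+\sup E$. For periodic solutions \eqref{energy2} gives
\begin{equation}\label{fric}
\iint|\nabla u|^2+\vr|v|^2\leq C(\kappa),\qquad\EE\leq C(\kappa)\Big(1+\iint p\Big).
\end{equation}
Together with (i) this yields $\EE\leq C\EE^{2/3}$.

(iii) Again \eqref{fric} holds. We test by $\varphi=\BB(\vr-\{\vr\})$. With constants depending on $h$,
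\[
\|\psi\|_{W^{1,\infty}}\leq C,\qquad\|\psi_t\|_\infty\leq C\|j\|_{6/5},\qquad\|v\|_\infty\leq C\|\nabla u\|_2.
\]
By \eqref{fisher} and \eqref{fric},
\[
\|j\|_{L^2L^{6/5}}\leq C\EE^{2/3}+C\EE^{1/3}\|\vr\|_{L^2}^{1/2}.
\]
Therefore $\iint\vr^{\gamma+1}\leq C(\iint p+\|\vr\|_{L^2}+\EE^{2/3})$. Young's inequality and \eqref{fric} finish the proof.
\end{proof}

\section{Compactness}\label{compact}

Let $(\vr_n,u_n)$ have mass $M$ and be defined on intervals which exhaust an open interval $I$. Suppose that $E_n$ is bounded on compact subintervals uniformly in $n$, that $f_n\rightharpoonup^*f$ in $L^\infty$, and that $\kappa_n\to\kappa$. We consider two situations:
\begin{enumerate}
\item[(a)] the solutions come from Proposition \ref{exist}, with $h,\kappa>0$ fixed and $\eps_n\to0$;
\item[(b)] they are $(0,h_n,\kappa_n)$-solutions with $h_n\to h=0$, where $h_n=0$ is allowed.
\end{enumerate}
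By \eqref{energy2} and Lemma \ref{bounds}, locally in time $u_n$ is bounded in $L^2H^1_0$ and $\vr_n$ in $L^{\gamma+\theta}$. In case (a), $\vr_n$ is bounded in $L^{\gamma+1}$, so the measures $\mu_b$ are bounded and $\eps_n\nabla\sqrt{\vr_n}\to0$ in $L^2$.

We pass to subsequences freely and denote weak limits by a bar. We write $(\vr,u)$ for the weak limit of $(\vr_n,u_n)$, and $p_n=\vr_n^\gamma$. The equations show that Lemma \ref{inertia} applies, so $(\vr,u)$ satisfies the continuity equation. For $b\in\RR$, \eqref{ren} or \eqref{reneps} bounds $t\mapsto\int b(\vr_n)\phi$ in $BV_{loc}$ for every $\phi\in C_c^\infty(\Omega)$. Consequently,
\begin{equation}\label{timecomp}
b(\vr_n)\to\overline b\quad\text{in }L^2_{loc}(I;H^{-1}_{loc}),\qquad\overline{b\,u}=\overline b\,u.
\end{equation}

\subsection{Decay of oscillations}

The first lemma replaces the effective viscous flux identity of \cite{Lions}. Put $\Sigma_n=\A\nabla u_n-p_n\mathbb I$. Locally in time this sequence is bounded in $L^q$ for some $q>1$.

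\begin{lem}\label{flux}
Let $\Gamma$ be any kernel, $b\in\RR$, $\phi\in C_c^\infty(I\times\Omega)$ and $w_n=\phi\,(b(\vr_n)-\overline b)$. Then
\[
\iint\Sigma_n:\nabla\Gamma*w_n\to0.
\]
\end{lem}

\begin{proof}
Let $B_n=\phi\,b(\vr_n)$. For small $R$ the field $\Gamma_R*B_n$ has compact support in $I\times\Omega$, and we use it in \eqref{weak}. We claim that
\begin{equation}\label{small}
\lim_{R\to0}\limsup_{n\to\infty}\Big|\iint\Sigma_n:\nabla\Gamma_R*B_n\Big|=0.
\end{equation}
The force and the friction contribute $O(R)$.

In case (b), $\partial_tB_n+\ddiv(B_nu_n)$ is bounded in $L^2$, and $\vr_nv_n$ is bounded in $L^\infty L^{2\gamma/(\gamma+1)}$. By Lemma \ref{kernel} and Young's convolution inequality, the inertial terms are at most
\[
C\|K_R\|_{L^{2\gamma/(2\gamma-1)}(\R^3)}=CR^{1-\frac3{2\gamma}}.
\]

In case (a), $\|\omega_h*\Gamma_R\|_{C^2}\leq CR$. So $\psi$ is $O(R)$ in $L^\infty W^{1,\infty}$. After a mollification in time, \eqref{reneps} shows that $\psi_t$ is $O(R)$ in $L^1L^\infty$, uniformly in the mollification. As $\vr_nv_n$ is bounded in $L^\infty L^1$ and $v_n\otimes j_n$ in $L^1$, the inertial terms are $O(R)$. This proves \eqref{small}.

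The same limit vanishes with $\phi\overline b$ in place of $B_n$, because $\nabla\Gamma_R*(\phi\overline b)\to0$ in every $L^q$, $1<q<\infty$. Finally, $\Gamma-\Gamma_R$ is smooth and $w_n$ is bounded. By \eqref{timecomp}, for fixed $R$ the sequence $\nabla(\Gamma-\Gamma_R)*w_n$ tends to zero in $L^q(I\times\Omega)$ for all $q<\infty$.
\end{proof}

Let $\langle\cdot\rangle$ denote the average with respect to the Young measure of $\vr_n$ at $(t,x)$. For a function $b$ of the density, let $V(b)\in[0,\infty]$ be its variance, that is, half the average of $|b(s)-b(s')|^2$ over independent $s,s'$. We also write $p(s)=s^\gamma$.

Fix a smooth, concave, nondecreasing $\tau$ with $\tau(y)=y$ for $y\leq1$ and $\tau$ constant for $y\geq3$. In the rest of this subsection the indices $k,l$ refer to the truncations $p_k(s)=k\tau(s^\gamma/k)\in\RR$. For $k\leq l$ we have $0\leq p_k'\leq p_l'\leq p'$. Hence
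\[
V(p_k)\uparrow V(p),\qquad V(p_l-p_k)\leq V(p-p_k)\leq V(p).
\]

\begin{lem}\label{cov}
We have $V(p)\in L^1_{loc}(I;L^1(\Omega))$. Moreover, with $c,C>0$ depending only on $\nu$ and $\|\A\|_\infty$,
\begin{equation}\label{key}
\overline{p_k\ddiv u}-\overline{p_k}\,\ddiv u\geq c\,V(p_k)-C\,V(p-p_k)\quad\text{a.e. in }I\times\Omega.
\end{equation}
\end{lem}

\begin{proof}
\textbf{The variance is integrable.} Use Lemma \ref{flux} with $\Gamma=z/(4\pi|z|^3)$, $b=p_k$ and $0\leq\phi\leq1$ supported in $J\times\Omega$, where $J\subset I$ is compact. Since $\overline{p\,p_k}-\overline p\,\overline{p_k}\geq V(p_k)$,
\[
\iint\phi V(p_k)\leq\lim_n\iint p_nw_n=\lim_n\iint\A\nabla u_n:\nabla\Gamma*w_n\leq C_J\Big(\iint\phi V(p_k)\Big)^{1/2}.
\]
Let $\phi\uparrow\mathbf 1_{J\times\Omega}$ and $k\to\infty$.

\textbf{The adapted kernel.} Let $\mathfrak m$ be a weak limit of $|\nabla u_n|^2$ in the sense of measures. Fix a point $z_0=(t_0,x_0)$ at which $\mathfrak m$ has finite upper density and which is a Lebesgue point of $\A$ and of all terms in \eqref{key}. Almost every point has these properties. Put $\A_0=\A(x_0)$ and define the matrix $\mathbb L(\xi)$ by
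\[
\mathbb L(\xi)a\cdot a'=\A_0(a\otimes\xi):(a'\otimes\xi).
\]
Concentrating test functions at $x_0$ in \eqref{coercive} gives the Legendre--Hadamard condition $\mathbb L(\xi)a\cdot a\geq\nu|\xi|^2|a|^2$.

Define $\Gamma$ by $\widehat\Gamma(\xi)=-i\,\mathbb L(\xi)^{-T}\xi$. This symbol is smooth, odd, imaginary and homogeneous of degree $-1$, so $\Gamma$ is a real kernel. Plancherel's theorem gives, for bounded $w$ supported in $\Omega$,
\begin{equation}\label{planch}
\int\A_0\nabla u_n:\nabla\Gamma*w=\int w\,\ddiv u_n.
\end{equation}
The operator $\mathcal Tw=\ddiv(\Gamma*w)$ has the symbol $\xi\cdot\mathbb L(\xi)^{-T}\xi$. With $a=\mathbb L(\xi)^{-T}\xi$ this symbol equals $\mathbb L(\xi)a\cdot a$. It therefore lies between two positive constants $c_0,C_0$ which depend only on $\nu$ and $\|\A\|_\infty$.

\textbf{Localization.} Let $\zeta=\zeta_0((\cdot-z_0)/r)$ be a rescaled cut-off with $0\leq\zeta\leq1$, supported in the ball $U_r$ of radius $r$ about $z_0$. Put $y_n=\zeta\,(p_k(\vr_n)-\overline{p_k})$. The commutator $\nabla\Gamma*(\zeta y_n)-\zeta\,\nabla\Gamma*y_n$ has an integral kernel of size $O(|x-y|^{-2})$ which is smooth off the diagonal. As in Tartar's commutation lemma \cite{Tartar}, it tends to zero in $L^q(I\times\Omega)$ for all $q<\infty$: the part near the diagonal is uniformly small, and \eqref{timecomp} applies to the rest. Lemma \ref{flux} with $\phi=\zeta^2$ and \eqref{planch} now give
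\begin{equation}\label{loc}
\iint\zeta^2\big(\overline{p_k\ddiv u}-\overline{p_k}\,\ddiv u\big)=\lim_n\Big[\iint\zeta p_n\,\mathcal Ty_n-\iint\zeta(\A-\A_0)\nabla u_n:\nabla\Gamma*y_n\Big].
\end{equation}
By H\"older's inequality, the upper limit of the modulus of the last integral is at most
\[
C_k\,\mathfrak m(\overline{U_r})^{1/2}\,\|\A-\A_0\|_{L^4(U_r)}\,|U_r|^{1/4}=o(|U_r|).
\]

Consider the first integral on the right of \eqref{loc}. The sequence $\mathcal Ty_n$ tends weakly to zero in every $L^q$, $1<q<\infty$, and $p_n$ is bounded in $L^{1+\theta/\gamma}$. So we may replace $p_n$ by $p_l(\vr_n)-\overline{p_l}$, with an error whose upper limit in $n$ vanishes as $l\to\infty$. Writing $p_l=p_k+(p_l-p_k)$ and using the bounds on the symbol, we obtain
\[
\liminf_n\iint\zeta p_n\,\mathcal Ty_n\geq c_0\iint\zeta^2V(p_k)-C_0\Big(\iint\zeta^2V(p-p_k)\Big)^{1/2}\Big(\iint\zeta^2V(p_k)\Big)^{1/2}.
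\]
Apply Young's inequality, divide \eqref{loc} by $\iint\zeta^2$ and let $r\to0$. This is \eqref{key} at $z_0$.
\end{proof}

\begin{prop}\label{damping}
The limit $(\vr,u)$ satisfies \eqref{ren}. With $C=C(\gamma,\nu,\|\A\|_\infty,|\Omega|)$,
\begin{equation}\label{rate}
\int\big(\overline{\vr^\gamma}-\vr^\gamma\big)^{1/\gamma}(t)\leq C\,(t-\inf I)^{-1/\gamma}\quad\text{for a.e. }t\in I.
\end{equation}
If $I=\R$, then $\vr_n\to\vr$ in $L^\gamma_{loc}(\R;L^\gamma(\Omega))$, and $(\vr,u)$ is a $(0,h,\kappa)$-solution with force $f$.
\end{prop}

\begin{proof}
Put $\delta=\overline p-\vr^\gamma\geq0$ and $z=\overline p^{\,1/\gamma}$. Since $z^{\gamma-1}(z-s)\leq(z^\gamma-s^\gamma)_+$ for $s\geq0$,
\begin{equation}\label{deltaV}
\delta\leq\gamma z^{\gamma-1}(z-\vr)\leq\gamma\big\langle(z^\gamma-s^\gamma)_+\big\rangle\leq\gamma V(p)^{1/2}.
\end{equation}
Thus, locally in time, $\delta\in L^2$ and
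\begin{equation}\label{dom}
\big\langle|s-\vr|^{2\gamma}\big\rangle\leq\big\langle|s^\gamma-\vr^\gamma|^2\big\rangle=V(p)+\delta^2\in L^1.
\end{equation}
In case (b), \eqref{dom} and (R2) with $q=2\gamma$ give \eqref{ren} for the limit. In case (a) we have $\vr\in L^2$, and (R1) does the same.

Let $H_k(s)=s\int_0^sp_k(\sigma)\sigma^{-2}d\sigma$. This function is convex, satisfies $sH_k'-H_k=p_k$, and differs from an element of $\RR$ by a linear function. We pass to the limit in the equation for $H_k(\vr_n)$, using \eqref{timecomp} and, in case (a), the sign of $\mu_b$. Then we subtract the equation for $H_k(\vr)$. By \eqref{key}, the defect $\delta_k=\overline{H_k}-H_k(\vr)$ satisfies
\[
\partial_t\delta_k+\ddiv(\delta_ku)+\big(\overline{p_k}-p_k(\vr)\big)\ddiv u+cV(p_k)\leq CV(p-p_k)\quad\text{in }\mathcal D'(I\times\Omega).
\]

Now let $k\to\infty$. The function $s^\gamma/(\gamma-1)-H_k(s)$ is convex, so $0\leq\delta_k\leq\delta/(\gamma-1)$. Also $|\overline{p_k}-p_k(\vr)|\leq\langle|s^\gamma-\vr^\gamma|\rangle$, which lies in $L^2$ by \eqref{dom}. By dominated convergence, $\delta_k\to\delta/(\gamma-1)$ and $\overline{p_k}-p_k(\vr)\to\delta$ in $L^2$, while $V(p-p_k)\to0$ in $L^1$. Using \eqref{deltaV} once more, we arrive at
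\begin{equation}\label{deltaeq}
\delta_t+\ddiv(\delta u)+(\gamma-1)\,\delta\,\ddiv u+c\,\delta^2\leq0,
\end{equation}
with a new constant $c>0$.

Apply (R1) with $\beta(\delta)=(\delta+\sigma)^{1/\gamma}$, $\sigma>0$. The resulting coefficient of $\ddiv u$ is
\[
\gamma\delta\beta'(\delta)-\beta(\delta)=-\sigma(\delta+\sigma)^{1/\gamma-1},
\]
and its modulus is at most $\sigma^{1/\gamma}$. Letting $\sigma\to0$, we see that $Z=\delta^{1/\gamma}$ satisfies
\[
Z_t+\ddiv(Zu)+\frac c\gamma Z^{\gamma+1}\leq0.
\]
Since $Z\in L^2$, and $u/d\in L^2$ by Hardy's inequality, we may integrate over $\Omega$ without a boundary term. For $y=\int Z$, H\"older's inequality gives $y'+\frac c\gamma|\Omega|^{-\gamma}y^{\gamma+1}\leq0$, and \eqref{rate} follows.

If $I=\R$, then $\delta=0$. By strict convexity of $s^\gamma$ the Young measure is a Dirac mass, so $\vr_n\to\vr$ in $L^\gamma$ locally in time. Together with Lemma \ref{inertia}, this gives $\sqrt{\vr_n}v_n\to\sqrt\vr\,v$ in $L^2$. In case (a) we also have $\eps_nv_n\otimes\nabla\vr_n\to0$ in $L^1$. Hence we can pass to the limit in \eqref{weak}, and by weak lower semicontinuity in \eqref{energy2}.
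\end{proof}

\subsection{Limit passages with $\eps,h,\kappa\to0$}

We prove Theorem \ref{periodic}. Periodic solutions are defined on $I=\R$, so Proposition \ref{damping} applies to any sequence of type (a) or (b) with bounded energy, and the limit is again $T$-periodic.

First fix $h,\kappa>0$ and let $\eps\to0$ in the solutions from Proposition \ref{exist}. Their energy is bounded by Lemma \ref{bounds}(iii), and we obtain a periodic $(0,h,\kappa)$-solution. Next let $h\to0$. The energy is bounded by Lemma \ref{bounds}(ii), and we obtain a periodic $(0,0,\kappa)$-solution. Finally let $\kappa\to0$. Now the energy is bounded by \eqref{perbound}, and the limit is a $T$-periodic weak solution of \eqref{main} with mass $M$. \qed

\subsection{Limit passage with $t\to\infty$}

It remains to prove Theorem \ref{longtime}(ii). Denote the shifted solutions again by $(\vr_n,u_n)$. They are defined on $(-t_n,\infty)$, and by part (i) they satisfy $E_n\leq L$ on every compact interval for large $n$. This is case (b) with $I=\R$ and $h_n=\kappa_n=0$. By Proposition \ref{damping}, the limit is a weak solution on $\R$, and $E\leq L$.

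The pressures $p_n$ are bounded in $L^\infty L^1$, so the momentum equation shows that $\vr_nu_n$ is weakly equicontinuous in time. This gives the stated convergence of the momenta.

By \eqref{ren}, $b(\vr_n)$ is weakly equicontinuous as well, for every $b\in\RR$. Since $\vr\in C(\R;L^1)$, it follows that $b(\vr_n(s_n))\rightharpoonup b(\vr(s))$ whenever $s_n\to s$. Applied to $b$ and $b^2$, this gives strong convergence of $b(\vr_n(s_n))$. Taking for $b$ truncations of the identity and using the bound in $L^\infty L^\gamma$, we conclude that $\vr_n(s_n)\to\vr(s)$ in $L^1$. Hence $\vr_n\to\vr$ in $C(J;L^1)$. \qed

\begin{rem}
The exact form $p=\vr^\gamma$ is essential in the passage to \eqref{deltaeq}, where the defects of the pressure and of the internal energy have to be proportional. Linearity of the stress is needed for the adapted kernel in Lemma \ref{cov}. We make no claim for other pressure laws or for nonlinear stresses, and none about uniqueness or stability of the periodic solutions.
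\end{rem}

\end{document}
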